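# Automatic continuity and sharp normal generation for unitary groups of II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every homomorphism from the unitary group of a McDuff II₁ factor, such as the hyperfinite factor, to any separable topological group is continuous. Dowerk and Thom proved this for projective unitary groups and SIN targets, and asked about general targets. We also show that an outer derivation into the affiliated operators obstructs automatic continuity. By a recent result of Huang, Kudaybergenov, Sukochev and Yan, the answer is therefore negative for free group factors. Finally, we remove the logarithm from the Dowerk–Thom normal generation bound, which gives the optimal order for every finite factor.

## 1. Introduction

Let $M$ be a finite factor with normalized trace $\tau$. We give $U(M)$ the strong topology, which is the $\|\cdot\|_2$-topology, and $PU(M)=U(M)/\mathbb T$ the quotient topology. For a non-scalar unitary $v$ put
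$$\ell(v)=\inf_{\lambda\in\mathbb T}\|1-\lambda v\|_1 .$$
Let $\operatorname{cn}(v)$ be the least $k$ such that every element of $PU(M)$ is a product of $k$ conjugates of $v^{\pm1}$.

A topological group has *automatic continuity* if every homomorphism from it to a separable topological group is continuous. A subset $W$ is *countably syndetic* if $W=W^{-1}$ and countably many translates of $W$ cover the group. The group is *$K$-Steinhaus* if $W^K$ is a neighbourhood of $1$ for every such $W$. Steinhaus groups have automatic continuity [RS, Proposition 2].

### Previous results

For II₁ factors with separable predual, Dowerk and Thom [DT, Theorems 1.3 and 1.4] proved the following.

1. $\operatorname{cn}(v)=O(|\log\ell(v)|/\ell(v))$ as $\ell(v)\to0$, with a universal constant.
2. Every homomorphism from $PU(M)$ to a separable SIN group is continuous. Here SIN means that the identity has a basis of conjugation-invariant neighbourhoods.

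Their paper ends with the question whether $U(M)$ and $PU(M)$ have automatic continuity.

Chand and Robert [CR] developed C\*-algebraic counterparts of these results. Full automatic continuity is known for $U(\ell^2)$ by Tsankov [Ts], and for unit groups of irreducible continuous rings in the rank topology by Bernard and Schneider [BS]. To my knowledge, the question had not been decided for any II₁ factor, and the bound in (1) had not been improved.

### New results

Let $R$ be the hyperfinite II₁ factor. A II₁ factor $M$ is *McDuff* if $M\cong M\bar\otimes R$.

**Theorem A.** There is a universal constant $K$ such that $U(M)$ and $PU(M)$ are $K$-Steinhaus for every McDuff II₁ factor $M$. In particular, both groups have automatic continuity. No separability assumption on $M$ is needed.

Let $\mathcal E(M)$ be the algebra of operators affiliated with $M\bar\otimes M^{op}$. A *derivation* is a complex-linear map $\delta:M\to\mathcal E(M)$ satisfying
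$$\delta(ab)=(a\otimes1)\delta(b)+(1\otimes b^{op})\delta(a).$$
It is *inner* if $\delta(a)=(a\otimes1-1\otimes a^{op})\xi$ for some $\xi\in\mathcal E(M)$.

**Theorem B.** Let $M$ be a II₁ factor with separable predual that admits a non-inner derivation into $\mathcal E(M)$. Then $U(M)$ and $PU(M)$ have homomorphisms to a Polish group that are discontinuous, even for the norm topology.

The recent preprint [HKSY, Corollary 1.2] shows that $L(\mathbb F_n)$ admits a non-inner derivation for $2\le n<\infty$. Given that result, Theorem A fails for free group factors, and the answer to the Dowerk–Thom question depends on the factor. Nothing else in this paper relies on [HKSY].

**Theorem C.** For every finite factor $M$ and every non-scalar $v\in U(M)$,
$$\frac1{\ell(v)}\le \operatorname{cn}(v)\le\frac{192}{\ell(v)}.$$
For $M=M_n(\mathbb C)$, the constant $192$ can be replaced by $48$, and conjugates of $v^{-1}$ are not needed.

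**Corollary D.**

1. If $M$ is McDuff, every unitary representation of the abstract group $U(M)$ on a separable Hilbert space is continuous.
2. Every action of the abstract group $U(R)$ by homeomorphisms on a nonempty compact metrizable space has a fixed point.
3. If $M$ is McDuff with separable predual, every derivation $M\to\mathcal E(M)$ is inner. Hence the first $L^2$-Betti number of $M$ in the sense of Connes and Shlyakhtenko [CS] is zero.

The earlier vanishing theorems for factors that I know of [Th, AK, PV] concern continuous derivations only.

### Method

The main new ingredient is Proposition 4.2. It expresses a sequence tending to zero, after passing to a subsequence, in terms of finitely many fixed coefficients and a subalgebra with large commutant. We then convert this ring identity into a group identity.

Encoding a sequence in finitely many elements is an old idea; see for example [Ga]. A related device is used for derivations in [BKS]. Other borrowed ideas are credited where they occur.

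## 2. Preliminaries

We write $[g,h]=ghg^{-1}h^{-1}$ and $\{a,b\}=ab+ba$. A *symmetry* is a self-adjoint unitary. We freely use three standard facts about II₁ factors: projections of equal trace are equivalent, maximal abelian subalgebras are diffuse, and unitaries with finite spectrum and equal spectral distribution are conjugate.

Let $\operatorname{rk}(x)$ be the trace of the range projection of $x$. It is subadditive, and $\operatorname{rk}(axb)\le\operatorname{rk}(x)$. A sequence of unitaries $(u_n)$ is *norm-null* if $\|u_n-1\|\to0$, and *rank-null* if $\operatorname{rk}(u_n-1)\to0$. The rank-null sequences form a normal subgroup of $U(M)^{\mathbb N}$.

Put $d(\theta)=\operatorname{diag}(e^{i\theta},e^{-i\theta})$, and let $C(\theta)$ be its conjugacy class in $SU(2)$. The next lemma is standard; compare [NS, Lemma 5.20] and [DN].

**Lemma 2.1.**

(a) If $0\le\theta\le\pi$ and $0\le\psi\le2\min(\theta,\pi-\theta)$, then $d(\psi)\in C(\theta)^2$.

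(b) If $\phi\in[0,\pi/2]$ and $\sin^2\phi=|\sin(\theta/2)|$, then $d(\theta)=[x,y]$ for some $x,y\in C(\phi)$.

In both parts, the conjugating matrices can be chosen as Borel functions of the parameters.

*Proof.* (a) Since $C(\pi-\theta)=-C(\theta)$, we may assume $\theta\le\pi/2$. The set $C(\theta)^2$ is connected and conjugation invariant, and it contains $1$ and $d(2\theta)$. So it contains every class of intermediate trace.

(b) The commutator of $d(\phi)$ with the real rotation by $\phi$ has trace $2-4\sin^4\phi=2\cos\theta$.

The last assertion holds because a continuous surjection of compact metric spaces has a Borel section. ∎

Part (a) of the next lemma is a version of Broise's argument [Br]; see also [DT, Section 3].

**Lemma 2.2.** Let $M$ be a II₁ factor.

(a) Every unitary in $M$ is a product of eight symmetries of trace zero.

(b) Every norm-null sequence has the form $[x_n,y_n][x_n',y_n']r_n$, where $(r_n)$ is rank-null and the other four sequences are norm-null.

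*Proof.* Call a unitary *balanced* if it equals $\operatorname{diag}(w,w^*)$ with respect to some unital system of $2\times2$ matrix units. The identity is balanced, and so is an orthogonal sum of balanced unitaries of corners. A balanced unitary is a product of two symmetries of trace zero:
$$\begin{pmatrix}w&0\\0&w^*\end{pmatrix}=\begin{pmatrix}0&w\\w^*&0\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

(a) Given $u$, choose orthogonal projections $p_n$, $n\ge1$, that commute with $u$ and have trace $2^{-n}$. We define unitaries $h_n,f_n\in p_nMp_n$ recursively, starting from $h_1=p_1$.

Given $h_n$, put $f_n=uh_n^*$ for odd $n$ and $f_n=h_n^*u$ for even $n$. Split $p_n=p'+p''$ into projections of equal trace that commute with $f_n$. Choose partial isometries $s',s''$ with initial projections $p',p''$ and final projection $p_{n+1}$. Then
$$b_n'=f_np'+s'f_n^*s'^*+p'',\qquad b_n''=f_np''+s''f_n^*s''^*+p'$$
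are balanced in the corner $p_n+p_{n+1}$. Define $h_{n+1}$ by $b_n'b_n''=f_n+h_{n+1}$.

Comparing the blocks $p_n$ gives
$$u=\Big(\sum_{n\text{ odd}}b_n'b_n''\Big)\Big(p_1+\sum_{n\text{ even}}b_n'b_n''\Big).$$
This is a product of four balanced unitaries.

(b) Let $u$ be unitary and let $m$ be even. With respect to suitable $m\times m$ matrix units, $u=\operatorname{diag}(t_1,\dots,t_m)$. Put $w_1=t_1$. For $j>1$, put $w_j=w_{j-1}t_j$ if $j$ is even and $w_j=t_jw_{j-1}$ if $j$ is odd. Then $u=abr$, where
$$\begin{aligned}
a&=\operatorname{diag}(w_1,w_1^*,w_3,w_3^*,\dots,w_{m-1},w_{m-1}^*),\\
b&=\operatorname{diag}(1,w_2,w_2^*,\dots,w_{m-2},w_{m-2}^*,1),\\
r&=\operatorname{diag}(1,\dots,1,w_m).
\end{aligned}$$
The unitaries $a,b$ are balanced and lie within $m\|u-1\|$ of $1$. Also $\operatorname{rk}(r-1)\le1/m$.

For a norm-null sequence $(u_n)$, use even integers $m_n\to\infty$ with $m_n\|u_n-1\|\to0$. By Lemma 2.1(b) and Borel functional calculus, each of the two resulting balanced sequences is a commutator of norm-null sequences. ∎

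## 3. Small sequences and the rank metric

In this section $M$ is any II₁ factor and $G=U(M)$. For a projection $p$ put
$$G_p=\{u\in G:u(1-p)=1-p\}\cong U(pMp).$$

Fix a countably syndetic set $W$ and write $G=\bigcup_m Wg_m$. Call a sequence $(u_n)$ *$k$-small* if, for every $g\in G$, we have $gu_ng^{-1}\in W^k$ for all large $n$.

Being $k$-small is preserved by passing to subsequences, by inversion, and by conjugation by a fixed element. The product of a $k$-small sequence and a $k'$-small sequence is $(k+k')$-small.

**Lemma 3.1.** There are sets $V_n\subset G$, each meeting every uncountable subgroup in an uncountable set, such that every sequence with $v_n\in V_n$ is $4$-small.

*Proof.* Put $V_n=\{h:g_mhg_m^{-1}\in W^2\text{ for all }m\le n\}$. If $g\in Wg_m$, then $gV_ng^{-1}\subset W^4$ for $n\ge m$.

Let $H$ be an uncountable subgroup. By the pigeonhole principle, there is an uncountable $H'\subset H$ such that each set $g_mH'g_m^{-1}$, $m\le n$, lies in a single right translate of $W$. Then $H'H'^{-1}\subset V_n$. ∎

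The next proof follows the scheme used by Kittrell and Tsankov [KT] for full groups; compare also [BS].

**Proposition 3.2.** There is $\varepsilon>0$ such that $\operatorname{rk}(u-1)<\varepsilon$ implies $u\in W^{34}$. Consequently, every rank-null sequence is $34$-small.

*Proof.* **Step 1.** We show that every nonzero projection $p$ has a nonzero subprojection $q$ with $G_q\subset W^{32}$.

Choose nonzero orthogonal projections $p_n\le p$. The symmetries in a maximal abelian subalgebra of a corner of $p_nMp_n$ of half the trace give an uncountable subgroup of $G$. So there is $v_n=1-2f_n\in V_n$ with $0\ne f_n\le p_n$ and $\tau(f_n)\le\tau(p_n)/2$. Choose a projection $q_n$ with $f_n\le q_n\le p_n$ and $\tau(q_n)=2\tau(f_n)$.

Suppose that for every $n$ there is $u_n\in G_{q_n}\setminus W^{32}$. Lemma 2.2(a), applied in $q_nMq_n$, gives
$$u_n=\prod_{j=1}^8h_{n,j}v_nh_{n,j}^{-1},\qquad h_{n,j}\in G_{q_n}.$$
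The $q_n$ are orthogonal, so we may replace $h_{n,j}$ by $h_j=\prod_m h_{m,j}$, which does not depend on $n$. Thus $(u_n)$ is $32$-small, a contradiction.

**Step 2.** Apply Step 1 successively to the countably syndetic sets $g_n^{-1}Wg_n$. We obtain nonzero projections $e_1\ge e_2\ge\cdots$ with
$$\tau(e_{n+1})\le\tau(e_n)/2,\qquad g_nG_{e_n}g_n^{-1}\subset W^{32}.$$

If the first assertion fails, there are projections $q_n$ with $\tau(q_n)\le\tau(e_n-e_{n+1})$ and elements $u_n\in G_{q_n}\setminus W^{34}$. The projections $r_n=\bigvee_{m\ge n}q_m$ decrease to $0$, and $\tau(r_n-r_{n+1})\le\tau(q_n)$. Hence there is $g\in G$ with
$$g^{-1}(r_n-r_{n+1})g\le e_n-e_{n+1}\qquad\text{for all }n.$$
It follows that $u_n\in gG_{e_n}g^{-1}$ for all $n$. Choosing $n$ with $g\in Wg_n$ gives $u_n\in W^{34}$, a contradiction.

For the second assertion, apply the first to each conjugate of $W$. ∎

## 4. Expressing a sequence with finitely many coefficients

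Let $\Lambda=I\sqcup J$, where $I$ and $J$ are countably infinite. Realize $R$ as the factor generated by pairwise anticommuting symmetries $c_\lambda$, $\lambda\in\Lambda$. Fix an order on $\Lambda$. For finite $S\subset\Lambda$, let $c_S$ be the ordered product of the $c_\lambda$ with $\lambda\in S$. These monomials are orthonormal in $L^2(R)$.

Let $N$ be a finite factor and put $M_0=N\bar\otimes R$. For $T\subset\Lambda$ define the algebras, without taking closures,
$$\mathcal C(T)=\operatorname{span}\{c_S:S\subset T\text{ finite}\},\qquad \mathcal B(T)=N\otimes_{\rm alg}\mathcal C(T).$$
Let $\mathcal B$ be the norm closure of $\mathcal B(\Lambda)$. The trace-preserving conditional expectation $\mathbb E_T$ onto the weak closure of $\mathcal B(T)$ deletes the monomials $c_S$ with $S\not\subset T$.

The automorphism that fixes $N$ and negates every $c_\lambda$ defines *even* and *odd* elements. Suppose $T\cap T'=\emptyset$, $a\in\mathcal B(T)$ and $b\in\mathcal C(T')$. Then $a$ and $b$ anticommute if both are odd, and commute if one of them is even.

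Fix $\lambda_0\in I$ and $\mu_0\in J$, and put
$$(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(1,\ c_{\lambda_0},\ c_{\mu_0},\ c_{\lambda_0}c_{\mu_0}).$$
Let $\mathcal X$ be the space of $4\times3$ arrays of odd elements of $\mathcal B(\Lambda)$. Let $\mathcal Y$ be the space of $4\times3$ arrays of odd elements of $\mathcal C(I)$. Give both the maximum norm, and define the bounded bilinear map
$$\Phi(a,b)=\sum_{j=1}^4\sum_{l=1}^3\kappa_j\{a_{jl},b_{jl}\}\qquad(a\in\mathcal X,\ b\in\mathcal Y).$$

The next lemma says that, after an arbitrarily small preliminary change of the values of $\Phi$, every sufficiently small correction can be realized. It is essential that $z_n$ and $\varepsilon$ are chosen before the corrections $y_n$.

**Lemma 4.1.** Let $a\in\mathcal X$, $b_1,\dots,b_m\in\mathcal Y$ and $\eta>0$. There are $z_1,\dots,z_m\in\mathcal B(\Lambda)$ and $\varepsilon>0$ with the following properties.

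(i) $\|z_n-\Phi(a,b_n)\|<\eta$, and $z_n=0$ whenever $b_n=0$.

(ii) For all $y_1,\dots,y_m\in\mathcal B(\Lambda)$ of norm less than $\varepsilon$, there are $a'\in\mathcal X$ and $b_n'\in\mathcal Y$ with
$$\|a'-a\|<\eta,\qquad\|b_n'-b_n\|<\eta,\qquad\Phi(a',b_n')=z_n+y_n\qquad(n\le m).$$

*Proof.* **Choice of $z_n$ and $\varepsilon$.** Choose a finite set $E\subset I$ containing $\lambda_0$, with $|E|$ divisible by $4$, such that
$$a_{jl}\in\mathcal B(J\cup E),\qquad (b_n)_{jl}\in\mathcal C(E)$$
for all indices. Choose $F\subset I\setminus E$ and a bijection $\lambda\mapsto\lambda'$ from $E$ to $F$.

The elements $(c_\lambda-c_{\lambda'})/\sqrt2$, $\lambda\in E$, are anticommuting symmetries. Since $4$ divides $|E|$, their product $\sigma$ is an even symmetry. It anticommutes with each $c_\lambda-c_{\lambda'}$. It commutes with each $c_\lambda+c_{\lambda'}$ and with all generators outside $E\cup F$. Thus conjugation by $\sigma$ exchanges $c_\lambda$ and $c_{\lambda'}$ and fixes the other generators.

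For small $t>0$ put
$$u_1=e^{it\sigma},\quad u_2=e^{-it\sigma},\quad u_3=1,\qquad \gamma_1=\gamma_2=\frac1{2\sin^2t},\quad\gamma_3=-\cot^2t.$$
The $u_l$ are even unitaries in $\mathcal C(I)$. Expanding $e^{it\sigma}=\cos t+i\sigma\sin t$ gives
$$\sum_{l=1}^3\gamma_l\,u_lxu_l^*=\sigma x\sigma\qquad(x\in M_0).\tag{1}$$

Put $\tilde a_{jl}=u_la_{jl}u_l^*$ and $z_n=\Phi(\tilde a,b_n)$. Fix $t$ so small that (i) holds and $\|\tilde a-a\|<\eta/2$. Then choose $\rho>0$, and after it $\varepsilon>0$, so that
$$\rho\,2^{|E|}\max_l|\gamma_l|<\eta,\qquad \rho^{-1}m\,2^{|E|}\varepsilon<\eta/2.\tag{2}$$

**Decomposing the corrections.** Let $y_1,\dots,y_m$ be as in (ii). From now on, $S$ ranges over the subsets of $E$ of even cardinality. Let $y_{n,j,S}$ be the even part of $\mathbb E_{\Lambda\setminus E}(\kappa_j^*y_nc_S^*)$. It belongs to $\mathcal B(\Lambda\setminus E)$ and has norm less than $\varepsilon$. Moreover,
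$$y_n=\sum_{j=1}^4\kappa_j\sum_Sy_{n,j,S}\,c_S.\tag{3}$$
Indeed, for each monomial $c_T$ there is exactly one $j$ such that $\kappa_j^*c_T$ contains an even number of generators both inside and outside $E$.

For the pairs $(n,S)$ choose distinct generators $\omega_{n,S}$, indexed by points of $I\setminus(E\cup F)$, that occur in none of $y_1,\dots,y_m$. Put
$$r_j=\sum_{n,S}y_{n,j,S}\,\omega_{n,S},\qquad \tilde s_n=\frac12\sum_Sc_S\,\omega_{n,S},\qquad s_n=\sigma\tilde s_n\sigma.$$
Every coefficient $y_{n,j,S}$ commutes with all the $c_{S'}$ and all the $\omega$'s. Every $c_S$ commutes with all the $\omega$'s. The anticommutation relations therefore give
$$\{r_j,\tilde s_n\}=\sum_Sy_{n,j,S}\,c_S.\tag{4}$$
Also, $r_j$ is odd in $\mathcal B(\Lambda\setminus E)$, and $s_n$ is odd in $\mathcal C(I\setminus E)$. By the choice of $E$,
$$\{r_j,(b_n)_{jl}\}=0,\qquad\{a_{jl},s_n\}=0.\tag{5}$$

**The correction.** Define
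$$a'_{jl}=u_la_{jl}u_l^*+\rho^{-1}r_j,\qquad (b_n')_{jl}=(b_n)_{jl}+\rho\gamma_l\,u_ls_nu_l^*.$$
These arrays lie in $\mathcal X$ and $\mathcal Y$, and (2) gives the required norm bounds. By (5), both mixed terms in the anticommutator vanish, so
$$\{a'_{jl},(b'_n)_{jl}\}=\{\tilde a_{jl},(b_n)_{jl}\}+\gamma_l\{r_j,u_ls_nu_l^*\}.$$
Summing and using (1), (4) and (3), we obtain
$$\Phi(a',b_n')=z_n+\sum_j\kappa_j\{r_j,\tilde s_n\}=z_n+y_n.\qquad∎$$

**Proposition 4.2.** Every sequence in $\mathcal B$ that tends to $0$ in norm has a subsequence $(x_n)$ of the form
$$x_n=\sum_{j=1}^{48}\alpha_j\,\xi_{n,j}\,\beta_j.$$
Here $\alpha_j,\beta_j\in\mathcal B$ do not depend on $n$, the $\xi_{n,j}$ lie in the norm closure of $\mathcal C(I)$, and $\|\xi_{n,j}\|\to0$.

*Proof.* We use two copies of $\Phi$ and correct them alternately. We will construct the subsequence together with *states* $(a^m,(b_n^m)_{n\ge1})$, where $a^m\in\mathcal X$, $b_n^m\in\mathcal Y$, and $b_n^m=0$ for $n>m$. States $-1$ and $0$ are zero. State $m$ will be a perturbation of state $m-2$.

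By *preparation $m$* we mean an application of Lemma 4.1 to $a^{m-2},b_1^{m-2},\dots,b_m^{m-2}$ with some $\eta_m\le2^{-m}$. It yields elements $z_1^m,\dots,z_m^m$ and a number $\varepsilon_m>0$, which we may take to be at most $2^{-m}$. Note that $z_m^m=0$.

The inductive hypothesis at stage $m$ is the following. The states through $m-1$, preparation $m$, and the terms $x_1,\dots,x_m$ have been chosen, and
$$\|x_n-\Phi(a^{m-1},b_n^{m-1})-z_n^m\|<\varepsilon_m\qquad(n\le m).\tag{6}$$
For $m=1$, perform preparation $1$ and choose $x_1$ of norm less than $\varepsilon_1$.

Assume (6) at stage $m$. Perform preparation $m+1$ with $\eta_{m+1}$ so small that
$$\|x_n-z_n^{m+1}-z_n^m\|<\varepsilon_m\qquad(n\le m).$$
By density there are $y_n\in\mathcal B(\Lambda)$ with
$$\|y_n\|<\varepsilon_m,\qquad\|x_n-z_n^{m+1}-z_n^m-y_n\|<\varepsilon_{m+1}.$$
Part (ii) of preparation $m$ provides state $m$, with $\Phi(a^m,b_n^m)=z_n^m+y_n$ for $n\le m$. This gives (6) at stage $m+1$ for $n\le m$.

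Choose $x_{m+1}$ to be a later term of the original sequence with norm less than $\varepsilon_{m+1}$. Since $b_{m+1}^m=0$ and $z_{m+1}^{m+1}=0$, inequality (6) also holds for $n=m+1$. This completes the induction.

States $m$ and $m-2$ differ by less than $2^{-m}$. So the even states converge in norm to some $(a^+,(b_n^+))$, and the odd states converge to some $(a^-,(b_n^-))$. Since $b_n^m=0$ for $m<n$, we have $\|b_n^\pm\|\le2^{1-n}$. Letting $m\to\infty$ in (6) and using Lemma 4.1(i) gives
$$x_n=\Phi(a^+,b_n^+)+\Phi(a^-,b_n^-).$$
Expanding the $24$ anticommutators gives the required $48$ terms. ∎

To pass from $\mathcal B$ to $M_0$, we use a case of the noncommutative Lusin theorem [Sa].

**Lemma 4.3.** Every norm-null sequence in $U(M_0)$ is the product of a norm-null sequence in $U(\mathcal B)$ and a rank-null sequence.

*Proof.* Let $h\in M_0$ be self-adjoint and let $\varepsilon>0$. We first find a self-adjoint $b\in\mathcal B$ with $\|b\|\le2\|h\|$ and $\operatorname{rk}(h-b)\le\varepsilon$. We may assume $h\ne0$.

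Put $h_0=h$. Given a self-adjoint $h_j$ with $\|h_j\|\le2^{-j}\|h\|$, put $b_j=\mathbb E_T(h_j)$ for a finite set $T$. Let $p_j$ be the spectral projection of $|h_j-b_j|$ for the interval $(2^{-j-1}\|h\|,\infty)$. Since $\mathbb E_T(h_j)\to h_j$ in $2$-norm, we can choose $T$ so that $\tau(p_j)\le2^{-j-1}\varepsilon$. Put $h_{j+1}=(h_j-b_j)(1-p_j)$.

Then $b=\sum_jb_j$ has norm at most $2\|h\|$. The difference $h-b=\sum_j(h_j-b_j)p_j$ has range under $\bigvee_jp_j$, as required.

Now let $(u_n)$ be norm-null. For large $n$, write $u_n=(1+ih_n)(1-ih_n)^{-1}$ with $h_n$ self-adjoint and $\|h_n\|\to0$. Apply the above to each $h_n$ with $\varepsilon=1/n$, and take the Cayley transform of the resulting $b$. The difference of the Cayley transforms of $h$ and $b$ is $2i(1-ih)^{-1}(h-b)(1-ib)^{-1}$, which has rank at most $\varepsilon$. ∎

## 5. Proof of Theorem A

We keep the notation of Section 4 and put $k=3072$. Choose pairwise distinct points $\mu_n,\mu_n'\in J$, $n\ge1$, and define the circle groups
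$$v_n(\theta)=\exp(\theta\,c_{\mu_n}c_{\mu_n'})\qquad(\theta\in\mathbb R).$$

**Lemma 5.1.** Let $\theta_n\notin\pi\mathbb Z$ and $v_n=v_n(\theta_n)$. Every norm-null sequence in $U(\mathcal B)$ has a subsequence, reindexed as $(u_n)_{n\ge1}$, with the following property. There are unitaries $X_j,Y_j,Z_j\in M_0$, $1\le j\le k$, such that
$$T(v)=\frac1k\sum_{j=1}^kX_jvY_jv^*Z_j$$
satisfies $T(1)=\frac12$ and $T(v_n)=\frac12u_n$ for all $n$.

*Proof.* By Proposition 4.2, we may assume $u_n-1=\sum_{j\le48}\alpha_j\xi_{n,j}\beta_j$.

The unitary $v_n$ commutes with $\mathcal C(I)$ and with $c_{\mu_m}$ for $m\ne n$. Moreover,
$$\Delta_n:=v_nc_{\mu_n}v_n^*-c_{\mu_n}=(\cos2\theta_n-1)c_{\mu_n}-(\sin2\theta_n)c_{\mu_n'},$$
so $\Delta_n^2=4\sin^2\theta_n$. Define
$$A=\sum_n2^{-n}c_{\mu_n},\qquad B_j=\sum_n\frac{2^n}{4\sin^2\theta_n}\,\xi_{n,j}c_{\mu_n}.$$
Pass to a further subsequence of $(u_n)$ and the corresponding $\xi_{n,j}$, keeping the sequence $(v_n)$ unchanged. In this way we make the series $B_j$ converge, with norms as small as we wish. Then
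$$(v_nB_jv_n^*-B_j)(v_nAv_n^*-A)=\xi_{n,j}.$$
Consequently the function
$$f(v)=\sum_{j=1}^{48}\alpha_j(vB_jv^*-B_j)(vAv^*-A)\beta_j\qquad(v\in U(M_0))$$
satisfies $f(1)=0$ and $f(v_n)=u_n-1$.

Expanding gives $192$ terms of the form $XvYv^*Z$, each containing a factor $B_j$. If the $B_j$ are small enough, we can rescale the coefficients so that $f(v)$ is the average of $192$ such terms with $X,Y,Z$ contractions.

In a finite von Neumann algebra every contraction is the average of two unitaries. Indeed, write $x=w|x|$ with $w$ unitary and use $w(|x|\pm i\sqrt{1-|x|^2})$. Hence $f(v)$ is the average of $8\cdot192=1536$ terms with unitary coefficients. Adding $1536$ terms equal to $1$ expresses $T=(1+f)/2$ in the required form. ∎

Now let $M$ be McDuff and $G=U(M)$, and fix a countably syndetic set $W\subset G$. Since $R\cong M_{2k}(\mathbb C)\otimes R$, we can write
$$M=M_{2k}(\mathbb C)\otimes M_0,\qquad M_0=N\bar\otimes R.$$
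In $M_{2k}(\mathbb C)$, let $p$ be the projection onto the first $k$ coordinates. Let $e\le p$ be the rank-one projection onto the sum of the first $k$ basis vectors.

**Step 1: from an average to a group word.** We use the linear combination of unitaries and oblivious amplitude amplification technique of [BCCKS].

For $v\in U(M_0)$ put $\hat v=p\otimes v+(1-p)$. By Lemma 3.1, we can choose $\theta_n\notin\pi\mathbb Z$ so that $(\hat v_n)$ is $4$-small.

Take a norm-null sequence in $U(\mathcal B)$, and pass to the subsequence $(u_n)$ given by Lemma 5.1. Put $X=\operatorname{diag}(X_1,\dots,X_k,1,\dots,1)$, and define $Y$ and $Z$ in the same way. With $Q=1-2e$, set
$$D(v)=X\hat vY\hat v^*Z,\qquad\Omega(v)=D(v)\,Q\,D(v)^*\,Q\,D(v).$$
Both belong to $G_p$, and $eD(v)e=e\otimes T(v)$. Expanding $Q$ gives $\Omega=D-2eD-2De+4DeD^*eD$, and therefore
$$e\Omega(v)e=e\otimes\big(4T(v)T(v)^*T(v)-3T(v)\big).$$
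This equals $-e\otimes u_n$ at $v=v_n$, and $-e$ at $v=1$.

A unitary whose $e$-corner is unitary commutes with $e$. Hence $U_n=\Omega(v_n)\Omega(1)^{-1}$ satisfies
$$U_n\in G_p,\qquad U_ne=eU_n=e\otimes u_n.\tag{7}$$

The word $\Omega(v)$ has fixed coefficients and six occurrences of $\hat v^{\pm1}$. So $U_n$ is a product of six conjugates of $\hat v_n^{\pm1}$ by elements independent of $n$. Thus $(U_n)$ is $24$-small.

**Step 2: removing the unwanted block.** Let $(u_n)$ and $(u_n')$ be norm-null in $U(\mathcal B)$. After passing to a common subsequence, Step 1 gives $24$-small sequences $(U_n)$ and $(U_n')$ satisfying (7) for $u_n$ and $u_n'$ respectively.

Choose a unitary $g\in M_{2k}(\mathbb C)$ with $ge=e$ and $g(p-e)g^*\le1-p$. Both $U_n$ and $gU_n'g^*$ are block diagonal for the partition $e$, $p-e$, $1-p$. The first is trivial on $1-p$, and the second is trivial on $p-e$. Therefore
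$$[U_n,gU_n'g^*]=e\otimes[u_n,u_n']+(1-e),$$
and this sequence is $96$-small.

**Step 3: sequences in a corner.** By Lemmas 2.2(b) and 4.3, every norm-null sequence in $U(M_0)\cong G_e$ is a product of two commutators of norm-null sequences in $U(\mathcal B)$ and one rank-null sequence. Here we use that the rank-null sequences form a normal subgroup.

By Step 2 and Proposition 3.2, every norm-null sequence in $G_e$ therefore has a $226$-small subsequence, since $2\cdot96+34=226$. By conjugation, the same holds in $G_f$ for every projection $f$ with $\tau(f)\le1/(2k)$.

**Step 4: norm-null sequences in $G$.** Put $q=4k$ and choose a partition $1=f_1+\dots+f_q$ into projections of trace $1/q$. The real Banach space $M_{sa}$ is the direct sum, over $j\le l$, of the self-adjoint parts of $f_jMf_l+f_lMf_j$. Denote the components of $h\in M_{sa}$ by $h_{jl}$. With the product taken in a fixed order, the map
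$$h\longmapsto-i\log\prod_{j\le l}e^{ih_{jl}}$$
is smooth near $0$, and its derivative at $0$ is the identity.

By the inverse function theorem, every norm-null sequence in $G$ is eventually a product of $q(q+1)/2$ norm-null sequences, each lying in a fixed group $G_{f_j\vee f_l}$. Since $\tau(f_j\vee f_l)\le1/(2k)$, Step 3 shows that it has a $113q(q+1)$-small subsequence.

**Step 5: the strong topology.** Suppose $\|u_n-1\|_2\to0$. Let $p_n$ be the spectral projection of $|u_n-1|$ for the interval $(\|u_n-1\|_2^{1/2},\infty)$. Then $\tau(p_n)\to0$, and
$$u_n=\big(u_n(1-p_n)+p_n\big)\big(u_np_n+1-p_n\big)$$
is the product of a norm-null sequence and a rank-null sequence. So $(u_n)$ has a $K$-small subsequence, where
$$K=113q(q+1)+34.$$
In particular, no sequence outside $W^K$ converges to $1$. Since $G$ is metrizable, $W^K$ is a neighbourhood of $1$.

Finally, the quotient map $U(M)\to PU(M)$ is open, and preimages of countably syndetic sets are countably syndetic. Hence $PU(M)$ is also $K$-Steinhaus. ∎

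## 6. Proofs of Theorem B and Corollary D

We use the theorem of Popa and Vaes [PV, Theorem 1]: *for a finite von Neumann algebra $M$, every derivation $M\to\mathcal E(M)$ that is continuous from the norm topology to the measure topology is inner.*

*Proof of Theorem B.* Since $M$ has separable predual, $\mathcal E=\mathcal E(M)$ is a Polish topological algebra in the measure topology. The formula
$$u\cdot\xi=(u\otimes(u^*)^{op})\xi$$
defines a jointly continuous action of $PU(M)$ on the additive group $\mathcal E$. Hence $H=\mathcal E\rtimes PU(M)$ is a Polish group.

Given a derivation $\delta$, put $\psi(u)=(1\otimes(u^*)^{op})\delta(u)$. Linearity gives $\psi(\lambda u)=\psi(u)$ for $\lambda\in\mathbb T$. The Leibniz rule gives $\psi(uv)=\psi(u)+u\cdot\psi(v)$. Thus $u\mapsto(\psi(u),\mathbb Tu)$ is a homomorphism $U(M)\to H$ that factors through $PU(M)$.

Suppose this homomorphism is continuous for the norm topology. Then $\delta(u_n)\to0$ in measure for every norm-null sequence $(u_n)$. Let $h_n$ be self-adjoint contractions with $\|h_n\|\to0$. The unitaries $u_n=\sqrt{1-h_n^2}+ih_n$ form a norm-null sequence, and $h_n=(u_n-u_n^*)/2i$. So $\delta(h_n)\to0$. Therefore $\delta$ is continuous, and by [PV] it is inner. A non-inner derivation thus gives a discontinuous homomorphism. ∎

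*Proof of Corollary D.* The unitary group of a separable Hilbert space and the homeomorphism group of a compact metrizable space are separable. So Theorem A gives (1) and shows that the actions in (2) are continuous. These actions have fixed points because $U(R)$ is extremely amenable [GP].

The first assertion of (3) follows from Theorems A and B. By Thom [Th, Corollaries 3.4 and 3.7], the first $L^2$-Betti number is the dimension of the space of derivations modulo inner derivations. This gives the second assertion. ∎

## 7. Proof of Theorem C

The function $\ell$ is subadditive, and invariant under inversion, conjugation and multiplication by scalars. A unitary $u$ of trace zero has $\ell(u)\ge1$, because $\|1-\lambda u\|_1\ge|\tau(1-\lambda u)|=1$. This proves the lower bound.

For the upper bound put $U=U(M)$ and, in this section,
$$k=\lfloor4/\ell(v)\rfloor+1.$$
Since $\ell(v)\le2$, we have $4/\ell(v)<k\le6/\ell(v)$.

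As in [NS] and [DT], we work with many copies of $SU(2)$ at once. The logarithm in [DT] comes from using only one spectral scale of $v$. The next lemma lets us use all scales.

**Lemma 7.1.** Let $g:[0,1)\to[0,\pi/2]$ be a nonincreasing step function, extended periodically, with $k\int_0^1g\ge\pi$. There are step functions $f_0,\dots,f_{k-1}$ such that, for all $x$,
$$0\le f_j(x)\le g(x+j/k),\qquad\sum_jf_j(x)=\pi/2.$$

*Proof.* The function $\Sigma(x)=\sum_{j=0}^{k-1}g(x+j/k)$ has period $1/k$. For $0\le x<1/k$, monotonicity gives
$$\Sigma(x)\ge k\int_{1/k}^1g\ge k\int_0^1g-\frac\pi2\ge\frac\pi2.$$
Take $f_j(x)=\pi g(x+j/k)/(2\Sigma(x))$. ∎

**Lemma 7.2.** Let $n\ge2$, $v\in U(n)$ and $m=\lfloor n/2\rfloor$. Then $v$ is conjugate to $\bigoplus_{r=0}^{m-1}\zeta_rd(\theta_r)$, with one further diagonal entry if $n$ is odd. Here $\zeta_r\in\mathbb T$, $\theta_r\in[0,\pi/2]$, and the numbers $g_r=\min(2\theta_r,\pi/2)$ satisfy
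$$\frac1m\sum_rg_r\ge\frac\pi4\,\ell(v).$$

*Proof.* Index the eigenvalues $z_j$ of $v$ by $\mathbb Z/n$. We have
$$\frac1n\sum_{a\in\mathbb Z/n}\frac1n\sum_j|z_j-z_{a-j}|=\frac1n\sum_j\|v-z_j\|_1\ge\ell(v).$$
Choose $a$ for which the inner average is at least $\ell(v)$. Complete the two-element orbits of $j\mapsto a-j$ to $m$ disjoint pairs. The mean distance between paired eigenvalues is then at least $\ell(v)$.

Write the $r$-th pair as $\zeta_re^{\pm i\theta_r}$ with $\theta_r\in[0,\pi/2]$. Its distance is $2\sin\theta_r$, and $g_r\ge\frac\pi4\cdot2\sin\theta_r$. ∎

### The matrix case

Order the blocks in Lemma 7.2 so that $g_r$ is nonincreasing. Let $g=g_r$ on $[r/m,(r+1)/m)$, and apply Lemma 7.1. With indices modulo $m$, we get
$$f_j(r/m)\le g_{r+\lfloor jm/k\rfloor}.$$

Let $v^U$ be the conjugacy class of $v$. Permuting the blocks cyclically and using Lemma 2.1(a), we see that $(v^U)^2$ contains $z_j\bigoplus_rd(f_j(r/m))$, where $z_j$ is diagonal and scalar on each block. (For odd $n$, the direct sum is extended by $1$.) Multiplying over $j$ gives
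$$z\bigoplus_rd(\pi/2)\in(v^U)^{2k},\qquad z=\prod_jz_j.$$
Since $C(\pi/2)^2=SU(2)$, it follows that $(v^U)^{4k}\supset z^2SU(2)^m$.

Conjugate this inclusion by permutation matrices so that the blocks are first $(1,2),(3,4),\dots$ and then $(2,3),(4,5),\dots$. Every diagonal matrix of determinant one is a product of two diagonal matrices, one from each of these block groups. So $(v^U)^{8k}$ contains a coset of the determinant-one subgroup in the diagonal torus. Modulo scalars, it therefore contains every diagonal unitary, and hence every unitary. Finally, $8k\le48/\ell(v)$.

### The II₁ case

Put $P=v^U(v^{-1})^U$. Define a continuous function on the circle by
$$\varphi(e^{i\theta})=\min\{2|\theta|,\ 2\pi-2|\theta|,\ \pi/2\}\qquad(|\theta|\le\pi).$$

**Step 1: a large commutator.** We claim that, with $s$ ranging over all symmetries,
$$\sup_s\tau\big(\varphi(vsv^*s)\big)\ge\frac\pi4\ell(v).\tag{8}$$
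Both sides are $\|\cdot\|_2$-continuous in $v$. For the left side, this follows by approximating $\varphi$ uniformly by trigonometric polynomials. So, in proving (8), we may assume that $v$ lies in a unital copy of $M_{2m}(\mathbb C)$ and has the form given in Lemma 7.2.

As $s_r$ ranges over the connected set of trace-zero symmetries of $M_2(\mathbb C)$, the element $d(\theta_r)s_rd(\theta_r)^*s_r\in SU(2)$ takes the values $1$ and $d(2\theta_r)$. We can therefore choose $s_r$ so that this element lies in $C(g_r/2)$. For $s=\bigoplus_rs_r$ we get $\tau(\varphi(vsv^*s))=\frac1m\sum_rg_r$. This proves (8).

Return to the given $v$. Since $k>4/\ell(v)$, we can fix $w=vsv^*s\in P$ with $\tau(\varphi(w))>\pi/k$.

**Step 2: elements with finite spectrum.** Let $q$ be the spectral projection of $w$ for the open upper half circle. Since $sws=w^*$, the projection for the open lower half circle is $sqs$. On the corner $q+sqs$ we can thus write $w=d(h)$, with $h\in qMq$ and $0\le h\le\pi$. On the complement, $w^2=1$.

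Let $A$ be a maximal abelian subalgebra of $qMq$ containing $h$. With functional calculus taken in $A$, we have $2\tau(\varphi(e^{ih}))=\tau(\varphi(w))$. Choose $\gamma\in A$ with finite spectrum such that
$$0\le\gamma\le\varphi(e^{ih}),\qquad2\tau(\gamma)>\pi/k.$$
Lemma 2.1(a) and Borel functional calculus give
$$d(\gamma')\oplus1\in P^2\qquad\text{for all }\gamma'\in A\text{ with }0\le\gamma'\le\gamma.\tag{9}$$

**Step 3: adding the shifts.** Let $g\ge0$ be the nonincreasing step function on $[0,1)$ that takes each value $t>0$ on a set of measure $2\tau(1_{\{t\}}(\gamma))$. Then $g\le\pi/2$ and $k\int g>\pi$. Take $f_0,\dots,f_{k-1}$ from Lemma 7.1, and fix a unital trace-preserving embedding $M_2(L^\infty[0,1))\subset M$.

The algebra $A$ is diffuse, and $f_j$ is bounded by a rearrangement of $g$. Hence $d(f_j)$ has the same spectral distribution as some element in (9). Both have finite spectrum, so they are conjugate. Thus $d(f_j)\in P^2$, and
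$$d(\pi/2)=\prod_jd(f_j)\in P^{2k}.$$

The left side is $i$ times a symmetry of trace zero. All such symmetries are conjugate and $i^8=1$, so Lemma 2.2(a) gives $U=P^{16k}$. Therefore
$$\operatorname{cn}(v)\le32k\le192/\ell(v).\qquad∎$$

Theorems A and B do not characterize the II₁ factors whose unitary groups have automatic continuity. In particular, they leave open the case of factors with property Gamma that are not McDuff.
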